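\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\ii}{\mathrm i}\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}\newcommand{\eps}{\varepsilon}
\newcommand{\fH}{\mathfrak H}\newcommand{\cN}{\mathcal N}\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}\newcommand{\cT}{\mathcal T}\newcommand{\sT}{\mathsf T}
\newcommand{\wT}{\widehat\Theta}\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\im}{Im}

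\title{Time-dependent correlation functions of the local $2D$ cubic\\ nonlinear Schr\"odinger equation from a dilute Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the time-dependent correlation functions of the Wick-ordered cubic nonlinear Schr\"odinger equation (NLS) on $\mathbb T^2$ from the Gibbs state of a Bose gas at temperature $\tau\to\infty$. The range $\eps$ of the interaction may be as small as $\exp(-\tau^{1-\delta})$, and our condition on $\log(1/\eps)$ is sharp up to powers of $\log\tau$. Earlier dynamical results in two dimensions concerned a fixed nonlocal interaction, and earlier equilibrium results required $\eps\gg\tau^{-1/2}$. The proof combines a cluster expansion on a short interval of imaginary time, a double commutator identity, and a uniqueness theorem for weak solutions of the NLS with Gibbs-dominated marginals. On the circle we obtain convergence for every choice of $\eps\to0$, including the delta interaction.
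\end{abstract}

\section{Setup and main result}

Let $\Lambda=\R^d/\Z^d$ with $d\in\{1,2\}$, fix $\kappa>0$, and consider the defocusing cubic NLS
\begin{equation}\label{NLS}
\ii\partial_tu=(-\Delta+\kappa)u+|u|^2u\,,
\end{equation}
with the nonlinearity Wick ordered if $d=2$. Bourgain \cite{B94,B96} showed that \eqref{NLS} has a flow $S_t$ that preserves the Gibbs measure $\nu$. The statistics of this flow are described by the \emph{time-dependent correlation functions}
\[
\int X^1(S_{t_1}u)\cdots X^m(S_{t_m}u)\,\dd\nu(u)\,.
\]
Our goal is to obtain them as limits of thermal correlation functions of interacting bosons.

This problem was treated for $d=1$ by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS19}; see \cite{RS} for the focusing case. They consider bounded nonlocal interactions, and reach \eqref{NLS} along an unspecified sequence of interaction ranges $\eps_\tau\to0$ given by a diagonal argument. Nam, Zhu and Zhu \cite{NZZ} recently treated the Hartree equation in dimensions two and three, for a fixed regular interaction and for observables that depend on finitely many Fourier modes.

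The equilibrium problem, in which all $t_j$ vanish, has been studied more extensively \cite{LNR15,FKSS17,LNR21,FKSS22}. The local two-dimensional measure was first derived in \cite{FKSS25}, for $\eps\geq\exp(-(\log\tau)^{1/2-c})$. This was extended to $\eps=\tau^{-\eta}$ with $\eta<1/24$ in \cite{JR} (for the free energy), and with $\eta<1/2$ by Liang \cite{L}. The value $\eta=1/2$ is the threshold of the dilute regime, where $\eps$ is smaller than the distance between particles. Here we derive the local two-dimensional dynamics, and we do so far inside the dilute regime.

We now fix notation. Let $\fH=L^2(\Lambda;\C)$, with scalar product linear in the second argument. The operator $h=-\Delta+\kappa$ has eigenfunctions $e_k(x)=\ee^{2\pi\ii k\cdot x}$ and eigenvalues $\lambda_k=4\pi^2|k|^2+\kappa$. We write $u_k$ for Fourier coefficients, $\Pi_N$ for the projection onto $|k|\leq N$, and $u_N=\Pi_Nu$ (cutoffs are always capital letters). Let $w\in C_c(\R^d)$ be even and nonnegative with $\int w=1$. Given $\eps\equiv\eps_\tau\to0$, set
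\[
w_\tau(x)=\sum_{n\in\Z^d}\eps^{-d}\,w\Big(\frac{x-n}{\eps}\Big)\,,\qquad \hat w_\tau(k)=\hat w(\eps k)\,.
\]
Except in Theorem \ref{thm:1d} and Section \ref{sec:1d}, we take $d=2$ and assume in addition that $\hat w\geq0$.

\subsection{The quantum problem}
On the bosonic Fock space $\bigoplus_n\fH^{(n)}$ let $\phi_\tau(x)$ be the annihilation operator multiplied by $\tau^{-1/2}$. Its Fourier modes $\phi_k$ satisfy $[\phi_k,\phi_l^*]=\delta_{kl}/\tau$. Define
\[
H_{\tau,0}=\sum_k\lambda_k\phi_k^*\phi_k\,,\qquad \cN_\tau=\sum_k\phi_k^*\phi_k\,,\qquad
\cW_\tau\big|_{\fH^{(n)}}=\frac1{\tau^2}\sum_{i<j}w_\tau(x_i-x_j)\,.
\]
The Hamiltonian, the Gibbs state and the time evolution are
\[
H_\tau=H_{\tau,0}+\cW_\tau-\alpha_\tau\cN_\tau\,,\quad \Gamma_\tau=\frac{\ee^{-H_\tau}}{\tr\ee^{-H_\tau}}\,,\quad \rho_\tau(A)=\tr(\Gamma_\tau A)\,,\quad \Psi_\tau^tA=\ee^{\ii t\tau H_\tau}A\,\ee^{-\ii t\tau H_\tau}\,.
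\]
The free Green function $G_\tau=\tau^{-1}(\ee^{h/\tau}-1)^{-1}$ has eigenvalues $g_k\leq1/\lambda_k$ and kernel $G_\tau(x-y)$. We choose the chemical potential
\begin{equation}\label{alpha}
\alpha_\tau=\varrho_\tau+\beta_\tau+\theta_\tau\,,\qquad \varrho_\tau=G_\tau(0)\,,\qquad\beta_\tau=\int w_\tau G_\tau\,,\qquad \theta_\tau\to\theta\in\R\,.
\end{equation}
For $\eps\gg\tau^{-1/2}$ this is the renormalization of \cite{FKSS25,L}, up to $o(1)$ and normalizations.

A bounded operator $\xi:\fH^{(q)}\to\fH^{(p)}$, with $p,q\geq0$, defines the function $a_\xi(f)=\langle f^{\otimes p},\xi f^{\otimes q}\rangle$ on $\fH$. Let $\Theta_\tau(\xi)$ be its normal-ordered quantization, in which $f$ and $\bar f$ are replaced by $\phi_\tau$ and $\phi_\tau^*$. For a trace-class Fourier multiplier $C=(c_k)\geq0$ put
\[
\wick{a_\xi}_C=\exp\Big(-\sum_kc_k\,\partial_{f_k}\partial_{\bar f_k}\Big)a_\xi\,.
\]
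This is a finite sum of functions $a_\eta$, where $\eta$ is a multiple of an $r$-fold partial trace of $\xi$ against $C^{\otimes r}$, so that $\|\eta\|\lesssim(\tr C)^r\|\xi\|$. The \emph{renormalized observable} $\wT_\tau(\xi)$ is the normal-ordered quantization of $\wick{a_\xi}_{G_\tau}$. Examples are the fields $\phi_\tau(f)$ with $f\in\fH$, and the densities $\int f\,(\phi_\tau^*\phi_\tau-\varrho_\tau)$ with $f\in L^\infty$.

\subsection{The classical problem}
Let $\mu$ be the law of $u=\sum_k\lambda_k^{-1/2}\omega_ke_k$, where the $\omega_k$ are independent standard complex Gaussians. With $\sigma_N=\sum_{|k|\leq N}\lambda_k^{-1}$, set
\[
\cM^N=\|u_N\|_2^2-\sigma_N\,,\quad V^N=\frac12\int\big(|u_N|^4-4\sigma_N|u_N|^2+2\sigma_N^2\big)-\theta\cM^N\,,\quad F^N_k=\lambda_ku_k+\partial_{\bar u_k}V^N\,.
\]
Along dyadic $N\to\infty$ these converge to limits $\cM,V,F_k$, almost surely and in $L^p(\mu)$ for all $p<\infty$. Moreover $\ee^{-V^N}\to\ee^{-V}$ in every such $L^p(\mu)$; see \cite{S,OT}. The Gibbs measure and the classical state are
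\[
\dd\nu=\frac{\ee^{-V}\dd\mu}{\int\ee^{-V}\dd\mu}\,,\qquad\rho(X)=\int X\,\dd\nu\,.
\]
The Wick-ordered NLS $\ii\partial_tu=(h-\theta)u+\wick{|u|^2u}$ is the system
\begin{equation}\label{WNLS}
\ii\partial_tu_k=F_k(u)\,,\qquad k\in\Z^2\,.
\end{equation}
The classical observable $\wT(\xi)$ is the limit in $L^p(\mu)$ of $\wick{a_\xi}_{\Pi_Nh^{-1}}(u_N)$. It exists by \eqref{isometry} below.

\begin{definition}
A random process $u(t)$, $|t|\leq T$, with continuous Fourier coefficients is an \emph{admissible solution} if it almost surely satisfies \eqref{WNLS} in integrated form, and the laws of $u(t)$ have densities that are bounded in $L^2(\mu)$ uniformly in $t$.
\end{definition}

\begin{theorem}[Uniqueness of weak solutions]\label{thm:unique}
\begin{itemize}
\item[(i)] Two admissible solutions on the same probability space with the same initial value coincide almost surely.
\item[(ii)] There are $\nu$-preserving maps $S_t$, defined $\nu$-almost everywhere, such that $t\mapsto S_tu$ is an admissible solution if $u$ has law $\nu$.
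\end{itemize}
\end{theorem}

Bourgain's solutions are admissible (see the formulation in \cite[Theorem 1.3]{DNY}). By (i), $S_t$ is therefore his flow, multiplied by $\ee^{\ii\theta t}$. The point of (i) is that no structure is assumed of the solutions, whereas uniqueness in \cite{B96,DNY} refers to limits of truncated equations or to a prescribed ansatz. We write $\Psi^tX=X\circ S_t$.

\subsection{Statement of the main results}

\begin{theorem}[Convergence for the local nonlinearity in two dimensions]\label{thm:main}
Let $d=2$, and suppose that $\eps_\tau\to0$ and
\begin{equation}\label{range}
\log(1/\eps_\tau)=O\big(\tau(\log\tau)^{-A}\big)\quad\text{for every }A>0\,.
\end{equation}
Then for all $m$, all bounded $\xi^j:\fH^{(q_j)}\to\fH^{(p_j)}$ and all $t_j\in\R$,
\begin{equation}\label{main}
\lim_{\tau\to\infty}\rho_\tau\Big(\Psi_\tau^{t_1}\wT_\tau(\xi^1)\cdots\Psi_\tau^{t_m}\wT_\tau(\xi^m)\Big)=\rho\Big(\Psi^{t_1}\wT(\xi^1)\cdots\Psi^{t_m}\wT(\xi^m)\Big)\,.
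\end{equation}
\end{theorem}

Condition \eqref{range} allows every power law $\eps=\tau^{-\eta}$, as well as $\eps=\exp(-\tau^{1-\delta})$. To our knowledge, the theorem is new for $\eps\leq\tau^{-1/2}$ even when all $t_j$ vanish. Only logarithmic improvements of \eqref{range} are possible.

\begin{theorem}[Failure for shorter ranges]\label{thm:fail}
Let $d=2$. If $\log(1/\eps_\tau)\geq\tau(\log\tau)^5$, then $\rho_\tau(\cN_\tau-\varrho_\tau)\to\infty$. Thus \eqref{main} fails for $m=1$ and $\xi^1$ the identity on $\fH$.
\end{theorem}

In one dimension no restriction is needed. There we take $\alpha_\tau=0$, $V=\frac12\int|u|^4$ and $\Theta(\xi)=a_\xi(u)$, and $S_t$ is the flow of \eqref{NLS} on $\fH$. We also allow $\eps_\tau=0$, meaning $w_\tau=\delta$, which is the Lieb--Liniger gas.

\begin{theorem}[Convergence on the circle]\label{thm:1d}
Let $d=1$, and let $\eps_\tau\geq0$ be any family tending to zero. Then \eqref{main} holds with $\Theta_\tau,\Theta$ in place of $\wT_\tau,\wT$.
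\end{theorem}

\begin{remark}
Theorem \ref{thm:1d} removes the choice of a special sequence from the local theorem of \cite{FKSS19}. In two dimensions we do not settle the logarithmic window between Theorems \ref{thm:main} and \ref{thm:fail}. It contains the Gross--Pitaevskii scaling $\log(1/\eps)\asymp\tau$, where one expects a limit after the coupling constant and $\alpha_\tau$ are corrected by the scattering length.
\end{remark}

\subsubsection*{Conventions}
The constants $C,c>0$, and those implicit in $\lesssim$, do not depend on $\tau$ or on cutoffs. A quantity is \emph{negligible} if it is $O((\log\tau)^{-A})$ for every $A$. This property is preserved by taking roots and by multiplying with powers of $\log\tau$. The Schatten classes are denoted by $\mathfrak S^p$. A \emph{polynomial} is a polynomial in finitely many $u_k,\bar u_k$. Polynomials are dense in the Gaussian Sobolev spaces $W^{1,p}(\mu)$, and hence in $L^p(\nu)$, for $p<\infty$. We often use hypercontractivity: $\|X\|_{L^p(\mu)}\leq p^{r/2}\|X\|_{L^2(\mu)}$ for $p\geq2$ and $X$ a sum of Wiener chaoses of order at most $r$.

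\section{Strategy of the proof}\label{sec:strategy}

We first compare $\Gamma_\tau$ with a mixture of coherent states. For $f\in\fH$ let $|f\rangle$ be the normalized coherent state with $\phi_\tau(x)|f\rangle=f(x)|f\rangle$. Set
\[
Q(f)=\iint w_\tau(x-y)|f(x)|^2|f(y)|^2\,,\qquad V_\tau(f)=\tfrac12Q(f)-\alpha_\tau\|f\|_2^2+c_\tau\,,
\]
where $c_\tau=\frac12\varrho_\tau^2+(\beta_\tau+\theta_\tau)\varrho_\tau-\frac12\int w_\tau G_\tau^2$. Then $V_\tau(f)=\langle f|I_\tau|f\rangle$ for $I_\tau=\cW_\tau-\alpha_\tau\cN_\tau+c_\tau$. Let $\chi=\sum_kg_k^{1/2}\omega_ke_k$ be the Gaussian field with covariance $G_\tau$, and define
\[
\zeta_\tau=\E\,\ee^{-V_\tau(\chi)}\,,\qquad\widetilde\Gamma_\tau=\zeta_\tau^{-1}\,\E\big[\ee^{-V_\tau(\chi)}|\chi\rangle\langle\chi|\big]\,.
\]

\begin{proposition}[The equilibrium state]\label{prop:eq}
Under \eqref{range}, $\|\Gamma_\tau-\widetilde\Gamma_\tau\|_{\mathfrak S^1}$ is negligible and $\rho_\tau(\ee^{\cN_\tau-\varrho_\tau})\leq C$.
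\end{proposition}

Let $\cA$ be the $*$-algebra of families $A=(A_\tau)$ generated by the $\Psi_\tau^t\wT_\tau(\xi)$. Fix a sequence of $\tau$ tending to infinity and a free ultrafilter on it, and let $\rho_\infty(A)$ be the limit of $\rho_\tau(A_\tau)$ along the ultrafilter. For a polynomial $P$ put
\[
\cL P=-\ii\sum_k\big(F_k\,\partial_{u_k}P-\bar F_k\,\partial_{\bar u_k}P\big)\,.
\]

\begin{proposition}[The limiting evolution]\label{prop:dyn}
Assume \eqref{range}.
\begin{itemize}
\item[(i)] The functional $\rho_\infty$ is finite on $\cA$, and $\rho_\infty(AB)=\rho_\infty(BA)$.
\item[(ii)] The identity \eqref{main} holds if all $t_j$ vanish.
\end{itemize}
Let $\mathcal H$ be the Hilbert space obtained from $\cA$ and $\langle A,B\rangle=\rho_\infty(A^*B)$, and let $U_t$ be the unitary group induced by $\Psi_\tau^t$. By (ii), $L^2(\nu)$ is a closed subspace of $\mathcal H$, in which $\wT_\tau(\xi)$ is identified with $\wT(\xi)$.
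\begin{itemize}
\item[(iii)] The map $t\mapsto U_tX$ is continuous for $X\in L^2(\nu)$, and $U_tP=P+\int_0^tU_s\cL P\,\dd s$ for every polynomial $P$.
\end{itemize}
\end{proposition}

We also use the superposition principle \cite[Theorem 7.1]{AT}. Let $b$ be a Borel vector field on $\R^{\mathbb N}$. Let $(\nu_t)_{|t|\leq T}$ be a weakly continuous curve of probability measures with $\iint|b_i|\,\dd\nu_t\,\dd t<\infty$ for all $i$, such that $\frac{\dd}{\dd t}\int f\,\dd\nu_t=\int b\cdot\nabla f\,\dd\nu_t$ for all smooth bounded cylinder functions $f$ with bounded derivatives. Then there is a process with marginals $\nu_t$ whose paths solve $\dot x=b(x)$ coordinatewise. If $b=-\ii F$ and $\nu_t\leq C\nu$, it is enough to test against polynomials, by their density in $W^{1,8}(\mu)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cT_t$ be the compression of $U_t$ to $L^2(\nu)$. Then $\cT_t1=1$ and $\cT_t^*=\cT_{-t}$. For polynomials $B,P$, the trace property gives
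\[
\langle|B|^2,\cT_t|P|^2\rangle=\rho_\infty\big(B\,(\Psi^t_\tau P)^*(\Psi^t_\tau P)B^*\big)\geq0\,.
\]
Such squares are dense in the positive cone of $L^2(\nu)$, so $\cT_t$ preserves positivity.

Let $g\geq0$ be bounded with $\rho(g)=1$. The probability measures $\nu_t=(\cT_{-t}g)\,\nu$ satisfy $\nu_t\leq\|g\|_\infty\nu$, and they solve the continuity equation by Proposition \ref{prop:dyn} (iii). The superposition principle yields an admissible solution $u(t)$ with marginals $\nu_t$. The process $S_tu(0)$ is admissible as well, so $u(t)=S_tu(0)$ by Theorem \ref{thm:unique}. Hence $\langle g,\cT_tX\rangle=\rho(g\,\Psi^tX)$, and $\cT_t=\Psi^t$. Since $\Psi^t$ is an isometry, it follows that $U_t=\Psi^t$ on $L^2(\nu)$.

Thus $A_j=\Psi_\tau^{t_j}\wT_\tau(\xi^j)$ and $X_j=\Psi^{t_j}\wT(\xi^j)$ are the same vector of $\mathcal H$. By the trace property, $\rho_\infty(A_1\cdots A_m)$ is continuous in each factor for the norm of $\mathcal H$, if the other factors are fixed in $\cA$. Choose polynomials $P_j\to X_j$ in $L^{2m}(\nu)$. Replacing the factors one at a time, we get
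\[
\rho_\infty(A_1\cdots A_m)=\lim_{P_1}\cdots\lim_{P_m}\rho(P_1\cdots P_m)=\rho(X_1\cdots X_m)\,.
\]
The result does not depend on the sequence or on the ultrafilter, which proves \eqref{main}.
\end{proof}

The scheme just used (convergence of generators, positivity, superposition, uniqueness) is that of \cite{NZZ}. Its inputs have to be proved differently for a local interaction. The commutator $\tau[H_\tau,\phi_k]$ has no useful norm bound for small $\eps$, so in Section \ref{sec:dyn} we work with a bounded function of the generator. The uniqueness proof of \cite{NZZ} uses $\sum_k|k|\,|\hat w(k)|<\infty$, and we replace it in Section \ref{sec:unique} by an averaging argument. Mixtures of coherent states and relative entropy are used for the equilibrium problem in \cite{L}. The new step in Section \ref{sec:eq} is an upper bound on the partition function that holds throughout \eqref{range}.

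\section{The equilibrium state: proof of Proposition \ref{prop:eq}}\label{sec:eq}

\subsection{The classical interaction}
From $G_\tau=\tau^{-1}\sum_{j\geq1}\ee^{-jh/\tau}$ and the heat kernel bound we get $0\leq G_\tau(x)\lesssim\log(2+\min\{\tau,|x|^{-2}\})$. With $K_\tau=\min\{\tau,1/\eps\}$, it follows that
\[
\varrho_\tau\lesssim\log\tau\,,\qquad\beta_\tau\lesssim\log K_\tau\,,\qquad\int w_\tau G_\tau^2\lesssim\log^2K_\tau\,.
\]
The numbers $\beta_{\tau,k}=\int w_\tau G_\tau e_k$ satisfy
\begin{equation}\label{betak}
|\beta_{\tau,k}-\beta_\tau|\lesssim\min\{1,\eps|k|\}\log K_\tau\,.
\end{equation}

\begin{lemma}\label{lem:nelson}
We have $\E V_\tau(\chi)=0$, and in particular $\zeta_\tau\geq1$. Moreover $\ee^{-V_\tau(\chi)}\to\ee^{-V}$ in $L^p(\mu)$ for all $p<\infty$.
\end{lemma}

\begin{proof}
We follow Nelson's argument \cite{S}; see \cite{FKSS25} for a related nonlocal version. With $n=|\chi|^2-\varrho_\tau$, and Wick ordering with respect to $G_\tau$,
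\begin{align*}
V_\tau(\chi)&=\tfrac12\langle n,w_\tau*n\rangle-(\beta_\tau+\theta_\tau)\int n-\tfrac12\int w_\tau G_\tau^2\\
&=\tfrac12\iint w_\tau(x-y)\,\wick{|\chi(x)|^2|\chi(y)|^2}+\sum_k(\beta_{\tau,k}-\beta_\tau-\theta_\tau)\,\wick{|\chi_k|^2}\,.
\end{align*}
Since $\hat w\geq0$, the first line gives $V_\tau\geq-C\log^2K_\tau$. The second gives $\E V_\tau=0$.

Let $2\leq K\leq K_\tau$, and let $V^K_\tau$ be $V^K$ with $\theta_\tau$ in place of $\theta$, so that $V_\tau^K\geq-C\log^2K$. Expand $V_\tau(\chi)-V_\tau^K$ in Wick monomials in the $u_k$, using $\chi_k=(\lambda_kg_k)^{1/2}u_k$ and $0\leq1-\lambda_kg_k\leq\lambda_k/\tau$. The coefficient of a quartic monomial with largest frequency $k_*$ is $O(\min\{1,|k_*|K^{-1/2}\}+K^{-1})$. By \eqref{betak}, that of $\wick{|u_k|^2}$ is $O(\langle k\rangle^{1/2}K^{-1/4})$. Young's inequality shows that $\sum\prod_i\langle k_i\rangle^{-7/4}<\infty$, where the sum runs over $k_1-k_2+k_3-k_4=0$. Therefore $\|V_\tau(\chi)-V_\tau^K\|_{L^2(\mu)}\lesssim K^{-c}$.

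This implies $V_\tau(\chi)\to V$ in $L^2(\mu)$. By hypercontractivity, it also implies that the event $V_\tau<-C\log^2K-1$ has probability at most $C\exp(-cK^c)$. For $K>K_\tau$ this event is empty. Hence $\E\,\ee^{-pV_\tau}$ is bounded for each $p$, and the claim follows.
\end{proof}

\subsection{The upper bound on the partition function}
Let $Z_\tau=\tr\ee^{-H_{\tau,0}-I_\tau}$, and put
\[
L=\log(1/\eps)\,,\qquad R=\min\{(\tau/L)^{1/3},\tau^{1/10}\}\,.
\]
By \eqref{range}, $1/R$ is negligible. We set $s=0$ if $\eps\geq\tau^{-2/3}$ (case A) and $s=R^{-2}$ otherwise (case B). In case B we have $s\tau\geq LR$.

Let $Z_{\tau,s}=\tr\ee^{-(1-s)H_{\tau,0}}$, and let $\psi$ be the Gaussian field with covariance $\tau^{-1}(\ee^{(1-s)h/\tau}-1)^{-1}$. Then $\ee^{-(1-s)H_{\tau,0}}=Z_{\tau,s}\,\E|\psi\rangle\langle\psi|$. The Golden--Thompson inequality gives
\begin{equation}\label{GT}
Z_\tau\leq Z_{\tau,s}\,\E\,\langle\psi|\ee^{-sH_{\tau,0}-I_\tau}|\psi\rangle\,.
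\end{equation}
The fraction $s$ of the kinetic energy is kept with the interaction in order to average $w_\tau$ along Brownian paths.

\begin{lemma}\label{lem:stab}
We have $sH_{\tau,0}+I_\tau\geq-C\tau^{2/3}$.
\end{lemma}

\begin{proof}
In case A, $\hat w\geq0$ gives $\cW_\tau\geq\frac12\cN_\tau^2-\frac{w_\tau(0)}{2\tau}\cN_\tau$, and $w_\tau(0)/\tau\lesssim\tau^{1/3}$. We complete the square.

In case B, divide $\Lambda$ into squares of side $\ell=\lceil\tau^{5/8}\rceil^{-1}\geq\eps$. Let $D$ be one of them and let $y\in D$. Since $w(0)>0$, there is a square $D'\subset D$ of side $c\eps$ on which $w_\tau(\cdot-y)\geq c\eps^{-2}$. Expanding in the Neumann basis of $D$, we see that the averages of a function $f$ satisfy $|f_D-f_{D'}|^2\lesssim\log(2\ell/\eps)\int_D|\nabla f|^2$. Together with Poincar\'e's inequality this gives
\[
\int_D\big(L|\nabla f|^2+w_\tau(\cdot-y)|f|^2\big)\geq c\,\ell^{-2}\int_D|f|^2\,.
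\]
On $\fH^{(n)}$ we have $sH_{\tau,0}+\cW_\tau\geq\tau^{-2}\sum_i\big(-L\Delta_i+\frac12\sum_{j\neq i}w_\tau(x_i-x_j)\big)$. Apply the previous inequality in $x_i$, in each square that contains another particle. At least $n-\ell^{-2}$ particles share their square with another one. Therefore
\[
sH_{\tau,0}+\cW_\tau\geq c\tau^{-2}\ell^{-2}(n-\ell^{-2})\geq c\tau^{1/4}\cN_\tau-C\tau^{1/2}\,.
\]
As $|\alpha_\tau|\lesssim\log\tau$ and $|c_\tau|\lesssim\log^2\tau$, the claim follows.
\end{proof}

With $J=(\tau R)^{1/2}$, define the small-field event
\[
\mathcal G=\Big\{\|\psi\|_\infty^2\leq\tau/R\,,\ \sum_{|k|>J}\lambda_k|\psi_k|\leq1\Big\}\,.
\]
For $|k|>J$ and large $\tau$, the variance of $\psi_k$ is at most $\lambda_k^{-20}$. So $|\psi_k|\leq\lambda_k^{-3}$ for all these $k$, outside an event of probability $O(\ee^{-\tau})$. By Bernstein's inequality, $\|\psi_J\|_\infty$ is at most twice the maximum of $|\psi_J|$ over a grid of $O(J^2)$ points, and each of these values has variance $O(\log\tau)$. Thus
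\begin{equation}\label{large}
\mathbb P(\mathcal G^c)\leq\tau^C\exp\big(-c\tau/(R\log\tau)\big)\,.
\end{equation}

\begin{lemma}\label{lem:cluster}
Let $\sT=\ee^{-sh/\tau}$ and $f=\sT^{1/2}\psi$. There is a deterministic negligible $\eta>0$ such that on $\mathcal G$
\[
\langle\psi|\ee^{-sH_{\tau,0}-I_\tau}|\psi\rangle\leq\exp\big(-\tau\langle\psi,(1-\sT)\psi\rangle-V_\tau(f)+\eta\,(Q(f)+1)\big)\,.
\]
\end{lemma}

\begin{proof}
Let $\mathbb W$ be the law of the Brownian motion $(\gamma_r)_{0\leq r\leq1}$ on $\Lambda$ with generator $\frac s\tau\Delta$ and uniform starting point. In case A the paths are constant. Define
\begin{equation}\label{activity}
z(\dd\gamma)=\tau\,\ee^{(\alpha_\tau-s\kappa)/\tau}\,\bar\psi(\gamma_0)\psi(\gamma_1)\,\mathbb W(\dd\gamma)\,,\qquad
\cU(\gamma,\gamma')=\frac1{\tau^2}\int_0^1w_\tau(\gamma_r-\gamma'_r)\,\dd r\,.
\end{equation}
By the Feynman--Kac formula the left-hand side equals $\ee^{-\tau\|\psi\|_2^2-c_\tau}\,\Xi$, where
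\[
\Xi=\sum_{n\geq0}\frac1{n!}\int\prod_{i=1}^nz(\dd\gamma^i)\prod_{i<j}\ee^{-\cU(\gamma^i,\gamma^j)}\,.
\]
Each $\gamma'_r$ is uniformly distributed, so $\int\cU(\gamma,\gamma')\,\mathbb W(\dd\gamma')=\tau^{-2}$ for every $\gamma$. On $\mathcal G$ we therefore have $b:=\sup_\gamma\int\cU(\gamma,\gamma')|z|(\dd\gamma')\lesssim1/R$.

For $\cU\geq0$ and $b<1/\ee$, the Mayer series of $\log\Xi$ converges, also for complex $z$. Its $n$-th term is bounded by $1/n!$ times the sum, over the $n^{n-2}$ trees on $n$ vertices, of $\int\prod_i|z|(\dd\gamma^i)\prod_{\{i,j\}}\cU(\gamma^i,\gamma^j)$, the last product running over the edges \cite{P,U}. We integrate out leaves until one edge remains, and use $|\ee^{-\cU}-1+\cU|\leq\cU^2$ in the term $n=2$. This gives
\begin{equation}\label{mayer}
\log\Xi=\int z-\frac12\iint\cU\,z\,z+O\Big(\iint\big(R^{-1}\cU+\cU^2\big)\,|z|\,|z|\Big)\,.
\end{equation}
The first term is
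\[
\tau\ee^{\alpha_\tau/\tau}\|f\|_2^2=\tau\langle\psi,\sT\psi\rangle+\big(\alpha_\tau+O(\alpha_\tau^2/\tau)\big)\|f\|_2^2\,,
\]
and $\|f\|_2^4\leq Q(f)$. It remains to show that $\iint\cU zz-Q(f)$ and the error in \eqref{mayer} are both negligible multiples of $Q(f)+1$.

In case A we have $f=\psi$, $z\geq0$, $\iint\cU zz=\ee^{2\alpha_\tau/\tau}Q(f)$ and $\cU\lesssim\tau^{-2/3}$, which suffices.

In case B, bound the product of the four values of $|\psi|$ in $|z||z|$ by the mean of their fourth powers. Conditionally on any one of the four endpoints, $\gamma-\gamma'$ is a Brownian motion with generator $\frac{2s}\tau\Delta$ and uniform starting point. Hence $\iint\cU|z||z|\lesssim\|\psi\|_4^4$, and
\begin{equation}\label{born}
\iint\cU^2|z||z|\lesssim\frac{\|\psi\|_4^4}{\tau^2}\sum_k|\hat w_\tau(k)|^2\min\Big\{1,\frac{\tau}{s|k|^2}\Big\}\lesssim\frac L{s\tau}\|\psi\|_4^4\leq\frac{\|\psi\|_4^4}R\,.
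\end{equation}
Here we used $|\hat w_\tau|\leq1$ and $\sum_k|\hat w_\tau(k)|^2\lesssim\eps^{-2}$. Next,
\[
\iint\cU\,z\,z=\ee^{2\alpha_\tau/\tau}\int_0^1\dd r\iint w_\tau(x-y)\,n_r(x)n_r(y)\,,\qquad n_r=\overline{\sT^r\psi}\;\sT^{1-r}\psi\,.
\]
On $\mathcal G$, Bernstein's inequality gives $\|\nabla\psi\|_4\lesssim J(\|\psi\|_4+1)$ and $\|h\psi\|_4\lesssim J^2(\|\psi\|_4+1)$. We also have $sJ^2/\tau=1/R$ and $\eps J\leq1/R$. So for $r\in[0,1]$ and $|x|\lesssim\eps$,
\[
\|\sT^r\psi-\psi\|_4+\|\psi(\cdot+x)-\psi\|_4\lesssim R^{-1}(\|\psi\|_4+1)\,.
\]
By H\"older's inequality, both $\iint\cU zz$ and $Q(f)$ equal $\|\psi\|_4^4+O(R^{-1})(\|\psi\|_4^4+1)$. This completes the proof.
\end{proof}

The weight $(Z_{\tau,s}/Z_{\tau,0})\,\ee^{-\tau\langle\psi,(1-\sT)\psi\rangle}$ has expectation one, since the exponential equals $\langle\psi|\ee^{-sH_{\tau,0}}|\psi\rangle$. Under the weighted law, $\psi$ is Gaussian with inverse covariance
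\[
\tau(\ee^{(1-s)h/\tau}-1)+\tau(1-\sT)=\sT G_\tau^{-1}\,,
\]
so that $f$ has the law of $\chi$. From $\|f\|_2^4\leq Q(f)$ we get $Q\leq4V_\tau+C\log^2\tau$. Differentiating in $s$ shows that $\log(Z_{\tau,s}/Z_{\tau,0})\lesssim s\tau$. In \eqref{GT} we now use Lemma \ref{lem:cluster} on $\mathcal G$ and Lemma \ref{lem:stab} on $\mathcal G^c$, and obtain
\[
\frac{Z_\tau}{Z_{\tau,0}}\leq\ee^{C\eta\log^2\tau}\,\E\,\ee^{-(1-4\eta)V_\tau(\chi)}+\ee^{C\tau/R^2+C\tau^{2/3}}\,\mathbb P(\mathcal G^c)\,.
\]
The last term is negligible by \eqref{large}. By Jensen's inequality the expectation is at most $\zeta_\tau^{1-4\eta}$. We conclude that
\begin{equation}\label{upper}
\log(Z_\tau/Z_{\tau,0})\leq\log\zeta_\tau+\text{negligible}\,.
\end{equation}

\subsection{Proof of Proposition \ref{prop:eq}}
The free Gibbs state is $\Gamma_{\tau,0}=\E|\chi\rangle\langle\chi|$. Relative entropy decreases under the map that sends a probability measure to the corresponding mixture of coherent states. Therefore
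\[
S(\widetilde\Gamma_\tau\|\Gamma_{\tau,0})\leq-\zeta_\tau^{-1}\E[V_\tau\ee^{-V_\tau}]-\log\zeta_\tau=-\tr(\widetilde\Gamma_\tau I_\tau)-\log\zeta_\tau\,,
\]
and consequently
\[
0\leq S(\widetilde\Gamma_\tau\|\Gamma_\tau)=S(\widetilde\Gamma_\tau\|\Gamma_{\tau,0})+\tr(\widetilde\Gamma_\tau I_\tau)+\log\frac{Z_\tau}{Z_{\tau,0}}\leq\log\frac{Z_\tau}{Z_{\tau,0}\,\zeta_\tau}\,.
\]
The first claim follows from \eqref{upper} and Pinsker's inequality. We also see that $Z_\tau/Z_{\tau,0}\geq\zeta_\tau\geq1$. Replacing $\theta_\tau$ by $\theta_\tau+1$ changes $I_\tau$ to $I_\tau-(\cN_\tau-\varrho_\tau)$. Thus \eqref{upper} and Lemma \ref{lem:nelson}, applied with $\theta_\tau+1$, give the second claim. \qed

\section{The limiting evolution: proof of Proposition \ref{prop:dyn}}\label{sec:dyn}

In this section, constants may depend on the number of factors in a product and on the degrees and norms of the $\xi$. They never depend on the times.

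An element of $\cA$ changes the particle number by a bounded amount, and its norm on $\{\cN_\tau\leq x\}$ is at most $C(x+\log\tau)^C$. For small $c$, the expectation of $\ee^{c\cN_\tau}$ is at most $\tau^C$ in both $\Gamma_\tau$ and $\widetilde\Gamma_\tau$. For the former this is Proposition \ref{prop:eq}. For the latter it follows from Lemma \ref{lem:nelson}, the Cauchy--Schwarz inequality and $\E\,\ee^{4c\|\chi\|_2^2}\leq\ee^{C\varrho_\tau}$. In every trace below we may therefore restrict to $\cN_\tau\leq\log^2\tau$, with an error smaller than any power of $1/\tau$. After this restriction, elements of $\cA$ have norm $O(\log^C\tau)$.

\subsection{Equal times}
If a Gaussian field has covariance $C$, then $\wick{a_\xi}_C$ evaluated at this field is the multiple Wiener integral of $(C^{1/2})^{\otimes p}\xi(C^{1/2})^{\otimes q}$. Its second moment is
\begin{equation}\label{isometry}
p!\,q!\,\big\|(C^{1/2})^{\otimes p}\xi(C^{1/2})^{\otimes q}\big\|_{\mathfrak S^2}^2\leq p!\,q!\,\|\xi\|^2\,\|C^{1/2}\|_{\mathfrak S^4}^{2(p+q)}\,.
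\end{equation}
Both $\Pi_Nh^{-1/2}$ and $G_\tau^{1/2}$ converge to $h^{-1/2}$ in $\mathfrak S^4$. Hence $\wT(\xi)$ exists, and $\wick{a_\xi}_{G_\tau}(\chi)\to\wT(\xi)$ in $L^p(\mu)$ for all $p<\infty$.

When a product of operators $\Theta_\tau(\eta)$ is brought into normal order, each contraction produces a factor $1/\tau$, and the norm of the new kernel is at most the product of the old norms. Proposition \ref{prop:eq} therefore gives
\begin{equation}\label{static}
\rho_\tau\Big(\prod_j\wT_\tau(\xi^j)\Big)=\zeta_\tau^{-1}\,\E\Big[\ee^{-V_\tau(\chi)}\prod_j\wick{a_{\xi^j}}_{G_\tau}(\chi)\Big]+\text{negligible}\,,
\end{equation}
uniformly in $\|\xi^j\|\leq1$. Together with Lemma \ref{lem:nelson}, this proves (ii).

\subsection{The double commutator}
Integrate by parts in the measure $\ee^{-V^N}\dd\mu$, use $\partial_{u_k}F_k^N=\lambda_k-\theta+2\cM^N$, and let $N\to\infty$. For every polynomial $P$ we obtain
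\begin{equation}\label{IBP}
\rho(F_kP)=\rho(\partial_{\bar u_k}P)\,,\qquad\rho(|F_k|^2)=\lambda_k-\theta+2\rho(\cM)\,.
\end{equation}
Double commutators have long been used to control thermal fluctuations; see \cite{FB,LNR21,NZZ}. Here their role is to reproduce the second identity in \eqref{IBP}.

\begin{lemma}\label{lem:double}
The number $D_k=\tau^2\rho_\tau([\phi_k^*,[H_\tau,\phi_k]])$ satisfies $D_k\leq\lambda_k+C\log\tau$ uniformly in $k$. For fixed $k$ we have $D_k\to\rho(|F_k|^2)$.
\end{lemma}

\begin{proof}
The commutation relations give
\[
\tau^2[\phi_k^*,[H_\tau,\phi_k]]=\lambda_k-\alpha_\tau+\sum_l\big(1+\hat w_\tau(k-l)\big)\phi_l^*\phi_l\,.
\]
This implies the bound. By \eqref{alpha}, the right-hand side equals
\[
\lambda_k-\theta_\tau+(\beta_{\tau,k}-\beta_\tau)+\sum_l\big(1+\hat w_\tau(k-l)\big)(\phi_l^*\phi_l-g_l)\,.
\]
We apply \eqref{static} to the last sum. Its classical counterpart tends to $2\cM$ in $L^2(\mu)$, because $\sum_l\big((1+\hat w_\tau(k-l))g_l-2/\lambda_l\big)^2\to0$ by dominated convergence. Now use \eqref{betak} and \eqref{IBP}.
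\end{proof}

Let $E_i$ and $p_i$ be the eigenvalues of $H_\tau$ and $\Gamma_\tau$, and let $A_{ij}$ denote matrix elements in a common eigenbasis. Then
\begin{equation}\label{Dk}
D_k=\tau^2\sum_{i,j}|(\phi_k)_{ij}|^2(E_i-E_j)(p_j-p_i)\,.
\end{equation}

\subsection{The trace property}
The inequality $4(\sqrt a-\sqrt b)^2\leq(a-b)(\log a-\log b)$ and \eqref{Dk} yield
\begin{equation}\label{central}
\big\|[\phi_k,\Gamma_\tau^{1/2}]\big\|_{\mathfrak S^2}^2\leq D_k/(4\tau^2)\,.
\end{equation}
We claim that $\|[\wT_\tau(\xi),\Gamma_\tau^{1/2}]\|_{\mathfrak S^2}$ is negligible. Write $\xi=\xi'+\xi''$ with $\xi'=\Pi_K^{\otimes p}\xi\,\Pi_K^{\otimes q}$ and $K=\tau^c$. Since $\|(1-\Pi_K)h^{-1/2}\|_{\mathfrak S^4}\lesssim K^{-1/2}$, it follows from \eqref{isometry} and \eqref{static} that $\wT_\tau(\xi'')\Gamma_\tau^{1/2}$ and $\Gamma_\tau^{1/2}\wT_\tau(\xi'')$ are negligible in $\mathfrak S^2$. The operator $\wT_\tau(\xi')$ is a combination of $O(K^C)$ monomials in $\phi_k,\phi_k^*$ with $|k|\leq K$, with coefficients $O(\log^C\tau)$. By the Leibniz rule and \eqref{central}, its commutator with $\Gamma_\tau^{1/2}$ has norm $O(K^C\tau^{-1}\log^C\tau)$. This is negligible for small $c$, which proves the claim.

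The norm of the commutator is invariant under $\Psi_\tau^t$. If $B$ is a generator of $\cA$ and $A\in\cA$, then $\rho_\tau(AB)$ and $\rho_\tau(BA)$ thus both differ negligibly from $\tr(\Gamma_\tau^{1/2}A\Gamma_\tau^{1/2}B)$. Hence
\begin{equation}\label{cyclic}
\rho_\tau(AB)-\rho_\tau(BA)\ \text{is negligible for all }A,B\in\cA\,.
\end{equation}

We prove boundedness by a chessboard argument. Fix a finite set of generators that contains $1$ and is closed under adjoints, and consider words of length $2^n$ in them. Let $M_j$ be the maximum of $|\rho_\tau(\cdot)|$ over the words containing $2^j$ consecutive letters that alternate between some $A$ and $A^*$. Thus $M_0$ is the maximum over all words. Moreover $M_n\leq C$, by the invariance of $\rho_\tau$ and \eqref{static}.

For $j<n$, use \eqref{cyclic} to rotate a word so that its alternating block ends in the middle. If $X,Y$ are the two halves, then $|\rho_\tau(XY)|^2\leq\rho_\tau(XX^*)\rho_\tau(Y^*Y)$, and $XX^*$ has an alternating block of twice the length. So $M_j^2\leq M_0M_{j+1}+\text{negligible}$. Since $M_0\lesssim\log^C\tau$, iteration gives $M_0^{2^n}\leq M_0^{2^n-1}M_n+\text{negligible}$. Therefore
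\begin{equation}\label{bounded}
M_0\leq C\,.
\end{equation}
Together with \eqref{cyclic}, this proves (i).

\subsection{The equation of motion}
Introduce the scalar product
\[
\langle A,B\rangle_\tau=\tfrac12\rho_\tau(A^*B+BA^*)=\sum_{i,j}\frac{p_i+p_j}2\,\bar A_{ij}B_{ij}\,.
\]
It is invariant under $\Psi_\tau^t$, and on $\cA$ it converges along the ultrafilter to the scalar product of $\mathcal H$. Let $x_{ij}=\tau(E_i-E_j)$ and $y(x)=2\tau\tanh(x/2\tau)$. Then $\tau(p_j-p_i)=\frac12(p_i+p_j)\,y(x_{ij})$. Define $\Phi_k$ by
\[
(\Phi_k)_{ij}=-y(x_{ij})\,(\phi_k)_{ij}\,.
\]
Since $y(x)^2\leq x\,y(x)$, \eqref{Dk} gives $\|\Phi_k\|_\tau^2\leq D_k$. Let $B$ be a polynomial, which we identify with its normal-ordered quantization. By (ii) and \eqref{IBP},
\[
\langle B,\Phi_k\rangle_\tau=\tau\rho_\tau([\phi_k,B^*])\to\rho(\partial_{\bar u_k}\bar B)=\rho(\bar BF_k)\,.
\]
Expanding the square and using Lemma \ref{lem:double}, we find
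\begin{equation}\label{strong}
\limsup_{\tau\to\infty}\|\Phi_k-B\|_\tau\leq\|F_k-B\|_{L^2(\nu)}\,.
\end{equation}

The operator $\Psi_\tau^t\phi_k-\phi_k+\ii\int_0^t\Psi_\tau^r\Phi_k\,\dd r$ has entries $(\ee^{\ii tx}-1)(1-y(x)/x)(\phi_k)_{ij}$, where $x=x_{ij}$. Since $(1-y(x)/x)^2\lesssim\tau^{-2}x\,y(x)$, we obtain
\begin{equation}\label{duhamel}
\Big\|\Psi_\tau^t\phi_k-\phi_k+\ii\int_0^t\Psi_\tau^r\Phi_k\,\dd r\Big\|_\tau\lesssim\frac{D_k^{1/2}}\tau\,.
\end{equation}
In particular, $X=\Psi_\tau^t\phi_k-\phi_k$ satisfies $\|X\|_\tau\lesssim|t|+1/\tau$. For $A,A'\in\cA$, the bounds \eqref{cyclic}, \eqref{bounded} and the Cauchy--Schwarz inequality give $\|AXA'\|_\tau^2\lesssim\|X\|_\tau+o(1)$, and the same holds for $X^*$. By telescoping, every polynomial $B$ satisfies
\begin{equation}\label{equi}
\|A(\Psi_\tau^tB-B)\|_\tau\leq C_{A,B}\,|t|^{1/2}+o(1)\,,
\end{equation}
uniformly in $|t|\leq1$. By density, $t\mapsto U_tX$ is continuous for all $X\in L^2(\nu)$.

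Combining \eqref{strong}, \eqref{duhamel} and \eqref{equi}, we get
\[
\|U_t\phi_k-\phi_k+\ii tB\|_{\mathcal H}\leq|t|\,\|F_k-B\|_{L^2(\nu)}+C_B|t|^{3/2}\,.
\]
As $B$ is arbitrary, $U_t\phi_k$ has derivative $-\ii F_k$ at $t=0$. Likewise $U_t\phi_k^*$ has derivative $\ii\bar F_k$.

Now let $P=X_1\cdots X_n$, where each $X_i$ is some $\phi_k$ or $\phi_k^*$, with derivative $\dot X_i\in L^4(\nu)$. For $A\in\cA$, the trace property gives
\[
\rho_\infty\big(A(\Psi_\tau^tP-P)\big)=\sum_i\rho_\infty\big(Y_i(t)(\Psi_\tau^tX_i-X_i)\big)\,,\qquad Y_i(t)=X_{i+1}\cdots X_n\,A\,\Psi_\tau^t(X_1\cdots X_{i-1})\,.
\]
By \eqref{equi}, $Y_i(t)\to Y_i(0)$ in $\mathcal H$. So the derivative of the left-hand side at $t=0$ is $\sum_i\langle Y_i(0)^*,\dot X_i\rangle$. For a polynomial $B$, the trace property gives $\langle Y_i(0)^*,B\rangle=\langle A^*,B\prod_{j\neq i}X_j\rangle$. Letting $B\to\dot X_i$ in $L^4(\nu)$, we see that the derivative equals $\langle A^*,\cL P\rangle$. Replacing $A$ by $\Psi_\tau^{-t}A$ and integrating in $t$ proves (iii). \qed

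\section{The classical problem: proof of Theorem \ref{thm:unique}}\label{sec:unique}

A direct $L^2$ estimate for the difference of two solutions truncated at frequency $N$ has growth rate $\|u_N\|_\infty^2$, which is a power of $\log N$. The truncation error is a negative power of $N$, so we need a rate $o(\log N)$. We obtain it by averaging over short time intervals, on which a solution is close to a linear one. The use of invariant measures to supply $L^\infty$ bounds in such a Gronwall argument goes back to \cite{B00}, and the lattice counting is of the kind used in \cite{B96}.

\subsection{Preliminary estimates}
For a trigonometric polynomial $f$ let $Y(f)=(|f|^2-2\|f\|_2^2)f$. Its Fourier coefficients are
\[
Y_k(f)=\sum_{\substack{k_1-k_2+k_3=k\\k_2\notin\{k_1,k_3\}}}f_{k_1}\bar f_{k_2}f_{k_3}-|f_k|^2f_k\,.
\]
The monomials in the sum are orthogonal in $L^2(\mu)$, up to exchanging $k_1$ and $k_3$. By Young's inequality, $\sum_{k_1-k_2+k_3=k}\prod_i\langle k_i\rangle^{-3/2}\leq C$. Hence $Y_k(u)=\lim_MY_k(u_M)$ exists, and
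\begin{equation}\label{tail}
\|Y_k(u)-Y_k(u_M)\|_{L^2(\mu)}^2\lesssim M^{-1/2}\quad(|k|\leq M)\,,\qquad\int\|\Pi_MY(u)\|_2^2\,\dd\mu\lesssim\log^3M\,.
\end{equation}
The second bound follows by comparing with $Y(u_{M^6})$. Moreover $F_k=(\lambda_k+2\cM-\theta)u_k+Y_k$.

Multiply an admissible solution by $\exp\big(\ii\int_0^t(2\cM(u)-\theta)\big)$. The result solves
\begin{equation}\label{gauged}
\ii\partial_tu=hu+Y(u)\,,
\end{equation}
and it satisfies $\E X(u(t))\lesssim\|X\|_{L^2(\mu)}$ for every $X\geq0$ that is invariant under constant phases. Only such $X$ occur below. Since $\cM$ is itself phase invariant, the transformation can be undone. It thus suffices to prove uniqueness for \eqref{gauged}, which we do on $[0,T]$; negative times are treated in the same way.

A trigonometric polynomial of degree $M$ satisfies $\|f\|_\infty\lesssim\|f\|_q$ for $q\geq\log M$. Combining this with translation invariance, hypercontractivity and \eqref{tail}, we see that $\|\ee^{-\ii rh}u_M\|_\infty$ and $\|\ee^{-\ii rh}\Pi_MY(u)\|_\infty$ have $L^p(\mu)$ norms $O_p(\log^3M)$, uniformly in $r$. Duhamel's formula then gives, for all $p<\infty$,
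\begin{equation}\label{linear}
\big(\E\|\ee^{-\ii rh}u_M(t)\|_\infty^p\big)^{1/p}\lesssim\log^3M\,,\qquad
\big(\E\|u_M(t+r)-\ee^{-\ii rh}u_M(t)\|_\infty^p\big)^{1/p}\lesssim|r|\log^3M\,.
\end{equation}
We will also use the Lipschitz bound
\begin{equation}\label{lip}
\|Y(f)-Y(g)\|_2\lesssim(\|f\|_\infty+\|g\|_\infty)^2\|f-g\|_2\,.
\end{equation}

Let $a(x)=\int_0^1\ee^{\ii rx}\dd r$. For $\delta\leq1$, and for any line or circle $\Sigma\subset\R^2$,
\begin{equation}\label{count}
\sum_{\Omega\in8\pi^2\Z}|a(\delta\Omega)|^2\lesssim\frac1\delta\,,\qquad\sum_{n\in\Sigma\cap\Z^2,\ |n|>K}\frac1{\lambda_n}\lesssim\frac1K\,.
\end{equation}
For the second bound, note that one of the two coordinates takes each value $j$ at most twice on $\Sigma$, and sum $\max\{K,|j|\}^{-2}$ over $j$.

\subsection{Two averaging lemmas}

\begin{lemma}\label{lem:forcing}
Let $r^u_N(t)=-\ii\int_0^t\ee^{-\ii(t-r)h}\,\Pi_N\big(Y(u(r))-Y(u_N(r))\big)\dd r$. Then $\E\sup_{t\leq T}\|r_N^u(t)\|_2\lesssim N^{-1/5}$.
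\end{lemma}

\begin{proof}
Let $M=N^6$ and $X(u)=\Pi_N(Y(u_M)-Y(u_N))$. By \eqref{tail}, replacing $\Pi_N(Y(u)-Y(u_N))$ by $X(u)$ costs $O(N^{-1/2})$. Divide $[0,T]$ into intervals $[t_j,t_{j+1}]$ of equal length $\delta\asymp N^{-1/2}$. The interval containing $t$ contributes at most $\delta^{1/2}\|X(u)\|_{L^2([0,T];\fH)}$, which has expectation $O(\delta^{1/2}\log^CN)$.

On each earlier interval, replace $u(r)$ by $\ee^{-\ii(r-t_j)h}u(t_j)$. By \eqref{linear} and \eqref{lip}, the total error has expectation $O(\delta\log^CN)$. What remains is bounded by $\delta\sum_j\|\bar X(u(t_j))\|_2$, where $\bar X(u)=\delta^{-1}\int_0^\delta\ee^{\ii rh}X(\ee^{-\ii rh}u)\,\dd r$. We have
\[
\int\|\bar X\|_2^2\,\dd\mu\lesssim\sum_{\substack{k_2\notin\{k_1,k_3\}\\N<\max|k_i|\leq M}}\frac{|a(\delta\Omega)|^2}{\lambda_{k_1}\lambda_{k_2}\lambda_{k_3}}\,,\qquad\Omega=8\pi^2(k_1-k_2)\cdot(k_3-k_2)\,.
\]
Fix $\Omega$ and all frequencies except a largest one. That frequency then lies on a line if it is $k_1$ or $k_3$, and on a circle if it is $k_2$. By \eqref{count}, the sum is $O((\delta N)^{-1}\log^2N)$. Altogether we get the bound $N^{-1/4}\log^CN$.
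\end{proof}

Define the quadratic form $q_f(g)=\int f^2\bar g^2-2\langle g,f\rangle^2$. Its associated bilinear form on $\fH$ has norm at most $3\|f\|_\infty^2$, and that of $q_f-q_{f'}$ has norm at most $3\|f-f'\|_\infty(\|f\|_\infty+\|f'\|_\infty)$. Writing $f$ and $g$ in terms of $f+g$ and $f-g$, one checks that
\begin{equation}\label{energy}
2\im\langle f-g,Y(f)-Y(g)\rangle=\im(q_f+q_g)(f-g)\,.
\end{equation}

\begin{lemma}\label{lem:matrix}
For $K\leq N$ and $\delta\leq1$, let
\[
\mathsf q(u)=\sup\Big\{\Big|\frac1\delta\int_0^\delta\big(q_{\ee^{-\ii rh}u_N}-q_{\ee^{-\ii rh}u_K}\big)(\ee^{-\ii rh}g)\,\dd r\Big|\;:\;g\in\Pi_N\fH\,,\ \|g\|_2=1\Big\}\,.
\]
Then $\|\mathsf q\|_{L^2(\mu)}\lesssim(\delta K)^{-1/2}\log^{3/2}N$.
\end{lemma}

\begin{proof}
This is a random tensor bound of the type in \cite{DNY2}. As in \cite{Br}, we prove it with the noncommutative Khintchine inequality \cite[Section 4.1]{T}. The latter states that, for matrices $X_i$ of dimensions at most $n$,
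\[
\E\Big\|\sum_i\omega_iX_i\Big\|^2\lesssim\log(2n)\,\max\Big\{\Big\|\sum_iX_iX_i^*\Big\|,\Big\|\sum_iX_i^*X_i\Big\|\Big\}\,.
\]
The two norms on the right are the squared norms of the block row and the block column formed by the $X_i$.

The matrix of $q_f$ is $\sum_{m+n=k+l,\,m\notin\{k,l\}}f_mf_n-\delta_{kl}f_k^2$. The diagonal part contributes at most $(\sum_{|k|>K}|u_k|^4)^{1/2}$ to $\mathsf q$, which is $O(1/K)$ in $L^2(\mu)$. The rest is bounded by the norm of the matrix $A(\omega,\omega)$, where
\[
A(\omega,\omega')_{kl}=\sum_{m,n}t_{klmn}\,\omega_m\omega'_n\,,\qquad t_{klmn}=\frac{a(\delta\Omega)}{\sqrt{\lambda_m\lambda_n}}\,,\qquad\Omega=\lambda_k+\lambda_l-\lambda_m-\lambda_n\,.
\]
The tensor $t$ is set to zero unless $m+n=k+l$, $m\notin\{k,l\}$, $\max\{|m|,|n|\}>K$, and all four frequencies are at most $N$. It is symmetric in $k,l$ and in $m,n$.

Let $\omega'$ be an independent copy of $\omega$. Since $\E A(\omega',\omega')=0$, the matrix $A(\omega,\omega)$ is the conditional expectation of $A(\omega+\omega',\omega-\omega')$ given $\omega$. It therefore suffices to estimate $A(\omega,\omega')$. Apply the Khintchine inequality first in $\omega$ and then in $\omega'$. This bounds $\E\|A(\omega,\omega')\|^2$ by $C\log^2N$ times the largest squared norm of $t$, viewed as a matrix with $k$ among the row indices and $l$ among the column indices. By symmetry there are two cases.

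If the row index is $(k,m,n)$, then the columns are orthogonal. The squared norm is $\max_l\sum_{k,m,n}|t_{klmn}|^2$, and $\Omega=8\pi^2(m-l)\cdot(n-l)$ with $m,n\neq l$.

If the row index is $(k,m)$, then the matrix is block diagonal in $j=m-k=l-n\neq0$. We bound each block by its Hilbert--Schmidt norm. Within a block, $\Omega=8\pi^2j\cdot(n-m+j)$.

In both cases we must sum $|a(\delta\Omega)|^2/(\lambda_m\lambda_n)$ over $m$ and $n$. Once $\Omega$ and the smaller of $m,n$ are fixed, the larger one lies on a line. By \eqref{count}, the sum is $O((\delta K)^{-1}\log N)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}
We first prove (i). Let $u,v$ be two solutions of \eqref{gauged} as above, with $u(0)=v(0)$. Set
\[
D=u_N-v_N-r_N^u+r_N^v\,,\qquad\eta=\sup_t\|r_N^u\|_2+\sup_t\|r_N^v\|_2\,.
\]
Then $D(0)=0$ and $\ii\partial_tD=hD+\Pi_N(Y(u_N)-Y(v_N))$. Let $K=(\log N)^A$, with a large constant $A$, and put
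\[
\Upsilon_0=\|u_K\|_\infty^2+\|v_K\|_\infty^2\,,\qquad\Upsilon=\Upsilon_0+\|u_N\|_\infty^2+\|v_N\|_\infty^2\,.
\]
By \eqref{lip} and \eqref{energy},
\begin{align}
\|\partial_t(\ee^{\ii th}D)\|_2&\lesssim\Upsilon\,(\|D\|_2+\eta)\,,\label{crude}\\
\partial_t\|D\|_2^2&=\im(q_{u_N}+q_{v_N})(D)+O\big(\Upsilon\eta\,(\|D\|_2+\eta)\big)\,.\label{fine}
\end{align}

Divide $[0,T]$ into intervals $I_j=[t_j,t_{j+1}]$ of equal length $\delta\asymp K^{-1/2}$. Put $\gamma_j=\int_{I_j}\Upsilon$ and $y_j=\|D(t_j)\|_2^2+\eta^2$. By \eqref{linear}, $\E\sum_j\gamma_j^2\lesssim\delta\log^CN$, where $C$ does not depend on $A$. For large $A$, the event $\max_j\gamma_j\leq1$ thus has probability tending to one. On this event, \eqref{crude} gives, for $t\in I_j$,
\begin{equation}\label{step}
\|D(t)\|_2^2\lesssim y_j\,,\qquad\|D(t)-\ee^{-\ii(t-t_j)h}D(t_j)\|_2\lesssim\gamma_j\,y_j^{1/2}\,.
\end{equation}

We integrate \eqref{fine} over $I_j$, writing $q_{u_N}=q_{u_K}+(q_{u_N}-q_{u_K})$, and likewise for $v$. The terms $q_{u_K}$ and $q_{v_K}$ contribute $O(y_j\int_{I_j}\Upsilon_0)$. In the other terms we make two replacements. First we replace $D$ by its linear evolution from time $t_j$, which costs $O(\gamma_j^2y_j)$ by \eqref{step}. Then we do the same for $u$ and $v$. By \eqref{linear}, this costs $\vartheta_jy_j$ with $\E\vartheta_j\lesssim\delta^2\log^CN$. What remains is bounded by $\delta\big(\mathsf q(u(t_j))+\mathsf q(v(t_j))\big)y_j$. Finally, the error term in \eqref{fine} contributes $O(\gamma_j\eta y_j^{1/2})=O(\delta y_j+\gamma_j^2\eta^2/\delta)$. Therefore
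\[
y_{j+1}\leq(1+Cb_j)\,y_j+C\gamma_j^2\eta^2/\delta\,,\qquad b_j=\delta+\gamma_j^2+\vartheta_j+\int_{I_j}\Upsilon_0+\delta\,\mathsf q(u(t_j))+\delta\,\mathsf q(v(t_j))\,.
\]
By \eqref{linear} and Lemma \ref{lem:matrix}, if $A$ is large enough then
\[
\E\sum_jb_j\lesssim\log^6K+\big(\delta+(\delta K)^{-1/2}\big)\log^CN\lesssim(\log\log N)^6\,.
\]
By Markov's inequality and Lemma \ref{lem:forcing}, with probability tending to one we have
\[
\sum_jb_j\leq(\log N)^{1/2}\,,\qquad\sum_j\gamma_j^2/\delta\leq(\log N)^{C+1}\,,\qquad\eta\leq N^{-1/6}\,.
\]
Since $y_0=\eta^2$, these bounds imply $\max_jy_j\lesssim\ee^{C\sqrt{\log N}}(\log N)^{C+1}N^{-1/3}$, which tends to zero. By \eqref{step}, $\sup_t\|u_N-v_N\|_2\to0$ in probability. This quantity is nondecreasing in $N$, so $u=v$.

We now prove (ii). By \eqref{IBP}, $\rho(\cL P)=0$ for every polynomial $P$. The superposition principle, applied to $\nu_t=\nu$, gives an admissible solution on $[-T,T]$ with all marginals equal to $\nu$. Take two copies of it that have the same initial value and are conditionally independent given this value. They coincide by (i), so the solution is a measurable function of its initial value. By (i) again, the maps $S_t$ defined in this way are consistent for different $T$. \qed

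\section{Shorter ranges: proof of Theorem \ref{thm:fail}}

The reason for the failure is that the particles almost never meet. Let $H'$ be $H_{\tau,0}$ with $\kappa$ replaced by $\kappa'=(\log\tau)^{-2}$, and let $Z'=\tr\ee^{-H'}$, so that $Z'\geq Z_{\tau,0}$. The Feynman--Kac formula writes $Z'$ as the mass of a positive measure on families of paths $(\gamma^i_r)_{0\leq r\leq1}$ with generator $\Delta/\tau$, whose endpoints are a permutation of their starting points. Let $\mathbb P'$ be the normalized measure. The interaction multiplies it by $\prod_{i<j}\ee^{-\cU(\gamma^i,\gamma^j)}$. This factor equals one unless two paths come within distance $C\eps$ at the same time, which we call a collision.

We bound the expected number of pairs that collide for $r\leq\frac12$; the other half of the interval gives the same number. Write one factor $\ee^{-H'/2}$ as a mixture of coherent states, as in Section \ref{sec:eq} with $s=\frac12$, and expand the other in paths. The expected number then equals $\frac12\E\iint\mathbf 1_{\rm collision}\,z\,z$. Here $z$ is as in \eqref{activity}, with $\kappa'$ in place of $\kappa$ and $\alpha_\tau=0$, and $\psi$ has the weighted Gaussian law described after Lemma \ref{lem:cluster}. Under this law $\E|\psi(x)|^2\lesssim1/\kappa'+\log\tau\lesssim\log^2\tau$. The expected number is therefore at most
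\[
C\tau^2(\log\tau)^4\,(\mathbb W\otimes\mathbb W)(\text{collision})\,.
\]

Under $\mathbb W\otimes\mathbb W$, the difference of the two paths is a Brownian motion with generator $\Delta/\tau$ and uniform starting point. Let $B$ be the disc of radius $C\eps$. The expected time spent in $B$ up to time $2$ is $2|B|$. Starting from any point of $B$, the expected time spent in $B$ up to time $1$ is at least $c|B|\int_{\tau\eps^2}^1\frac\tau r\,\dd r\geq c|B|\tau L$. By the strong Markov property, $(\mathbb W\otimes\mathbb W)(\text{collision})\lesssim(\tau L)^{-1}$. Hence $\mathbb P'(\text{collision})\lesssim\tau(\log\tau)^4/L\to0$.

In the free state $\ee^{-H'}/Z'$ the occupation of the zero mode is geometric. Thus $\mathbb P'(\cN_\tau\geq\log^2\tau)\geq\ee^{-1}-o(1)$. We have $H_\tau=H'+\cW_\tau-(\alpha_\tau-\kappa+\kappa')\cN_\tau$ and $\alpha_\tau\to\infty$. For large $\tau$ it follows that
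\[
\tr\ee^{-H_\tau}\geq\tfrac14Z_{\tau,0}\,\ee^{\frac34\alpha_\tau\log^2\tau}\,.
\]
On the other hand, $\cW_\tau\geq0$ gives
\[
\tr\big(\mathbf 1(\cN_\tau\leq\tfrac12\log^2\tau)\,\ee^{-H_\tau}\big)\leq Z_{\tau,0}\,\ee^{\frac12\alpha_\tau\log^2\tau}\,.
\]
So $\rho_\tau(\cN_\tau)\geq(\frac12-o(1))\log^2\tau$, whereas $\varrho_\tau\lesssim\log\tau$. \qed

\section{The one-dimensional problem: proof of Theorem \ref{thm:1d}}\label{sec:1d}

We follow the same proof with $\alpha_\tau=c_\tau=0$ and without Wick ordering. Thus $I_\tau=\cW_\tau\geq0$, $V_\tau=Q/2\geq0$ and $F_k=\lambda_ku_k+(|u|^2u)_k$. We describe the changes.

\emph{Equilibrium.} Since $\tr h^{-1}<\infty$, we have $\chi\to u$ in $L^p(\mu;L^4(\Lambda))$ for all $p<\infty$. Hence $\ee^{-V_\tau(\chi)}\to\ee^{-V}$ in $L^p(\mu)$, and $\zeta_\tau$ stays bounded away from zero. This replaces Lemma \ref{lem:nelson}, and Lemma \ref{lem:stab} is trivial. We take $L=1$ and $R=\tau^{1/10}$. Then \eqref{born} holds because $\sum_{k\neq0}k^{-2}<\infty$, and the rest of Lemma \ref{lem:cluster} is unchanged. The assumption $\hat w\geq0$ was used there, and in deriving \eqref{upper}, only to control terms containing $\alpha_\tau$, which are now absent.

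We obtain \eqref{upper}, uniformly in small $\eps>0$. It extends to $\eps=0$ by Fatou's lemma, since at fixed $\tau$ both $\zeta_\tau$ and the eigenvalues on each $\fH^{(n)}$ converge as $\eps\to0$. The entropy argument then gives the first claim of Proposition \ref{prop:eq}, and $Z_\tau\geq cZ_{\tau,0}$. In place of the second claim we use
\[
\rho_\tau(\ee^{\kappa\cN_\tau/2})\leq\frac{\tr\ee^{-H_{\tau,0}+\kappa\cN_\tau/2}}{Z_\tau}\leq C\,.
\]

\emph{The limiting evolution.} In Section \ref{sec:dyn}, the bound \eqref{isometry} is replaced by
\[
|a_\xi(f)-a_\xi(g)|\lesssim\|\xi\|\,\|f-g\|_2\,(\|f\|_2+\|g\|_2)^{p+q-1}\,,\qquad\E\|(1-\Pi_K)\chi\|_2^2\lesssim1/K\,.
\]
Lemma \ref{lem:double} now reads
\[
D_k=\lambda_k+\sum_l\big(1+\hat w_\tau(k-l)\big)\rho_\tau(\phi_l^*\phi_l)\to\lambda_k+2\rho(\|u\|_2^2)=\rho(|F_k|^2)\,.
\]
For $\eps=0$ the double commutator is understood as a quadratic form on $H^1$, which is the form domain on each sector and is preserved by $\phi_k$ and $\phi_k^*$. Proposition \ref{prop:dyn} follows as before.

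\emph{Uniqueness.} Since $\|u\|_\infty$ has all moments under $\mu$, an admissible solution almost surely satisfies $\int\|u(t)\|_\infty^3\,\dd t<\infty$. It thus obeys Duhamel's formula in $\fH$. Two such solutions with the same initial value agree, by Gronwall's inequality with the integrable rate $C(\|u\|_\infty^2+\|v\|_\infty^2)$. The flow of \eqref{NLS} preserves $\nu$ \cite{B94}, so it is admissible. The argument of Section \ref{sec:strategy} now completes the proof. \qed

\end{document}
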